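# Non-polyhedral area-minimizing soap-film cones in $\mathbb R^6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Simons' theorem, a perimeter-minimizing cone in $\mathbb R^n$, $n\le7$, is flat. We show that the analogous statement for soap films, whose sheets may meet along junctions, is false. There is an area-minimizing partition of $\mathbb R^6$ into eleven cones with curved interfaces. Its interface is a non-polyhedral Almgren minimal hypercone. For immiscible fluids with unequal surface tensions we construct such a cone in $\mathbb R^4$, the lowest possible dimension.

## 1. Introduction

A *partition* $\mathcal E=(E_k)$ of $\mathbb R^n$ is a finite family of sets of locally finite perimeter which are disjoint and cover $\mathbb R^n$, up to null sets. Given tensions $\gamma_{kl}=\gamma_{lk}>0$, its energy is the measure
$$\|\mathcal E\|=\sum_{k<l}\gamma_{kl}\,\mathcal H^{n-1}\llcorner(\partial^*E_k\cap\partial^*E_l).$$
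The partition is *minimizing* if $\|\mathcal E\|(B)\le\|\mathcal F\|(B)$ whenever $\mathcal F$ agrees with $\mathcal E$ outside a compact subset of an open ball $B$. Soap films correspond to $\gamma_{kl}\equiv1$.

A closed set $\Sigma$ of locally finite $\mathcal H^{n-1}$ measure is *Almgren minimal* if $\mathcal H^{n-1}(\Sigma\cap B)\le\mathcal H^{n-1}(f(\Sigma)\cap B)$ for every closed ball $B$ and every Lipschitz map $f$ with $f(B)\subset B$ and $f=\mathrm{id}$ outside $B$. We call a hypercone *polyhedral* if it lies in finitely many hyperplanes.

### Previous results

For two regions, minimizing cones are hyperplanes when $n\le7$ (Simons [Ss]), and this fails for $n=8$ (Bombieri, De Giorgi and Giusti [BDG]). For more regions, classifying the cones is a long-standing problem [SM].

- Taylor [T] proved that the only soap-film cones in $\mathbb R^3$ are the plane, $Y$ and $T$.
- The cones over the codimension-two skeleta of the regular simplex (Lawlor and Morgan [LM]) and, for $n\ge4$, of the cube (Brakke [Br]) are minimizing.
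- Valfells [V] classified the *piecewise linear* minimal hypercones in $\mathbb R^4$. There are five.
- Colombo, Edelen and Spolaor [CES] described minimizing clusters near $Y$ and $T$ singularities in all dimensions.
- Wang [W1, W2] proved that stable minimal surfaces with junctions and quadratic area growth in $\mathbb R^3$ have flat faces. The first paper allows weights and restricts the junction; the second treats orientable Plateau surfaces. He asked in [W1] for higher-dimensional versions.
- In the related capillary problem, minimizing cones in $\mathbb R^4$ are flat [CEL]. The non-flat minimizing cones of [FTW] lie in dimensions at least $8$.

To my knowledge, every previously known minimizing soap-film or immiscible-fluid hypercone in $\mathbb R^n$, $n\le7$, is polyhedral, and it was open whether Simons' theorem extends in this form. Curved low-dimensional examples were known for *anisotropic* energies [Mo].

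### New results

**Theorem A.** *For equal tensions, there is a minimizing partition of $\mathbb R^6$ into eleven open cones $A_1,A_2,A_3,B_1,\dots,B_8$ whose interface $\Sigma$ is not polyhedral.*

*The cone $\Sigma$ is invariant under the product of the symmetry groups of an equilateral triangle and a four-dimensional cube. Away from the mirrors of this group, each of the 24 interfaces between an $A_i$ and a $B_j$ is a nonempty real-analytic minimal hypersurface with no flat open subset.*

*Moreover, $\Sigma\times\mathbb R^{n-6}$ is a non-polyhedral Almgren minimal cone in $\mathbb R^n$ for every $n\ge6$.*

**Theorem B.** *Let $6/5\le\tau<\sqrt{3/2}$. Consider six fluids $A_1,A_2,A_3,B_1,B_2,B_3$, with tension $1$ between an $A_i$ and a $B_j$ and tension $\tau$ for all other pairs. There is a minimizing partition of $\mathbb R^4$ into six open cones whose interface is not polyhedral.*

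The dimension in Theorem B is optimal. In $\mathbb R^3$ the link of a minimizing cone is a finite geodesic net [AA], whatever the tensions.

So, for soap films with arbitrary junctions, the Bernstein property fails below the Simons dimension, even for minimizers. Equal tensions in $\mathbb R^4$ and $\mathbb R^5$ remain open. Our cones have junctions of higher codimension, so they do not decide the version of Wang's question with a single smooth junction.

### Method

We reduce to a capillary problem in a chamber $C$ of the reflection group. The contact angles would force a flat interface to have unit normal equal to a certain vector $v$ with $|v|<1$. Hence the interface cannot be flat. The two difficulties are to find a minimizer passing through the origin, and to show that it also minimizes among non-symmetric partitions.

Section 3 solves a regularized problem and confines its Gauss map to a small convex set. Sections 4 and 5 use this confinement to prove a uniform stability inequality, which forces a level set through the origin. Section 6 uses the same confinement to build a paired calibration, and then blows up.

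Paired calibrations are due to [LM, Br], and Lemma 2.1 is an explicit variant of Brakke's cube calibration. The regularization is modelled on Chambolle's level-set scheme [Ch]. The use of non-obtuse chamber angles in Lemma 3.2 is in the spirit of [AFS]. Standard facts on sets of finite perimeter are taken from [Ma].

## 2. The two configurations

Write $X=(x,y)\in\mathbb R^2\times\mathbb R^d=\mathbb R^n$, and put
$$\rho=|x|,\qquad\sigma=|y|,\qquad\hat x=(x/\rho,0),\qquad\hat y=(0,y/\sigma).$$
Let $p_1,p_2,p_3\in\mathbb R^2$ be the vertices of a centred equilateral triangle of side $\tau$, with $p_1=(\tau/\sqrt3,0)$. Let $C_1$ be the sector $0\le\theta\le\pi/3$ in polar coordinates.

- **Case I (Theorem A).** Here $d=4$ and $\tau=1$. The points $q_j$ are $\pm e_i/\sqrt2$, with $q_1=e_1/\sqrt2$, and $C_2=\{y_1\ge y_2\ge y_3\ge y_4\ge0\}$.
- **Case II (Theorem B).** Here $d=2$, $q_j=p_j$ and $C_2=C_1$.

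Let $S_i\subset\mathbb R^2$ be the open sector on which $p_i\cdot x$ is the strict maximum of the three products. Define $S'_j\subset\mathbb R^d$ from the $q_j$ in the same way.

The simplicial cone $C=C_1\times C_2$ is a fundamental domain for the group $\Gamma$ generated by reflections in its $n$ walls. Let $C^\circ$ be its interior, and let $C'$ be $C$ with all intersections of two walls removed. A *test function* is a Lipschitz function on $C$ with compact support in $C'$. It need not vanish on the walls. Test functions are dense in $W^{1,2}(C^\circ)$, because the removed set has codimension two.

Put
$$v=(p_1,-q_1),\qquad\zeta=|v|-|v|^2,\qquad K=C_1\times(-C_2),\qquad\mathcal K=\{Z\in K:|v+Z|\le1\}.$$
We have $|v|^2=5/6$ in Case I and $|v|^2=2\tau^2/3$ in Case II. In both cases $|v|<1$.

Let $n_1,\dots,n_n$ be the inward unit normals of $K$. Up to sign, they are also the inward normals of $C$. They satisfy $n_a\cdot n_b\le0$ for $a\ne b$. The number $c_a=v\cdot n_a$ equals $\tau/2$ for the two walls that separate different sectors, and is $0$ for the other walls.

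If $Z\in\mathcal K$ and $\nu=v+Z$, then at every point of $C'$
$$0\le v\cdot Z\le\zeta,\qquad\alpha:=\nu\cdot\hat x\ge\frac{\tau}{\sqrt{12}},\qquad\beta:=-\nu\cdot\hat y\ge\frac{\tau}{\sqrt{12}},\qquad\alpha^2+\beta^2\le1.\tag{2.1}$$
Indeed, any two vectors in $C_1$, or in $C_2$, have nonnegative inner product. So $\alpha\ge p_1\cdot x/\rho$ and $\beta\ge q_1\cdot y/\sigma$.

**Lemma 2.1.** *There are bounded divergence-free fields $Y_j$ on $\mathbb R^d$, permuted by the symmetry group in the same way as the $q_j$, such that almost everywhere:*

1. *$Y_j=q_j$ on $S_j'$;*
2. *$|Y_j-Y_{j'}|\le\tau$;*
3. *$|Y_j(y)+z|\le|q_1+z|$ for $y\in C_2$ and all $z\in C_2$.*

*Proof.* In Case II take $Y_j=q_j$. In Case I define, for $|t|\le1$,
$$a(t)=\frac{(1-t)(4+t)}{20},\qquad b(t)=\frac{27+16t-3t^2}{40}.$$
Then $a\ge0$, $0\le b\le1$, and
$$b'+ta'-2a=0,\qquad1-b^2-2a-3a^2=\frac{3(1-t)^3(13+7t)}{1600}\ge0.\tag{2.2}$$
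With $y'=(0,y_2,y_3,y_4)$, $M=\max_{i\ge2}|y_i|$ and $t=y_1/M$, set
$$U_{e_1}(y)=\begin{cases}e_1,&y_1\ge M,\\ b(t)e_1-a(t)y'/M,&|y_1|<M,\\-e_1/10,&y_1\le-M.\end{cases}$$
In the middle region the divergence is $(b'+ta'-2a)/M=0$. The field is continuous across $y_1=M$. Its normal component is continuous across $y_1=-M$, since $b(-1)-a(-1)=-1/10$. Hence it is divergence-free on $\mathbb R^4$.

Define all the $U_{\pm e_i}$ by symmetry, and let the $Y_j$ be these fields divided by $\sqrt2$. Property 1 is clear.

For the other properties let $y$ be in the interior of $C_2$, and put $t_i=y_i/y_1$. Then $U_{e_1}=e_1$, $U_{-e_1}=e_1/10$, and
$$U_{\pm e_i}=\pm b(\pm t_i)e_i-a(\pm t_i)\,\frac{y-y_ie_i}{y_1}\qquad(i\ge2).$$
By (2.2), all eight vectors have length at most $1$. They also satisfy $U\cdot z\le z_1$ for $z\in C_2$. This proves property 3.

For property 2 we check that all squared distances between the eight vectors are at most $2$. This is clear for pairs containing $U_{-e_1}$. For $i\ge2$,
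$$|U_{\pm e_i}-e_1|^2\le b^2+(1+a)^2+2a^2\le2,$$
$$|U_{e_i}-U_{-e_i}|^2\le\Big(\frac{27-3t_i^2}{20}\Big)^2+3\Big(\frac{3t_i}{10}\Big)^2\le\frac{729}{400}.$$
Finally, take two fields with different indices $i,j\ge2$, with coefficients $(a,b)$ and $(\bar a,\bar b)$. Their squared distance is at most
$$(b+\bar a)^2+(\bar b+a)^2+2(a-\bar a)^2\le(b^2+2a+3a^2)+(\bar b^2+2\bar a+3\bar a^2)\le2.\qquad\square$$

## 3. A capillary problem and its Gauss image

Fix $0<\varepsilon\le1-|v|$. For a function $u$, write
$$W=\sqrt{\varepsilon^2+|\nabla u|^2},\qquad\nu=\frac{\nabla u}{W},\qquad Z=\nu-v,\qquad\Pi=I-\nu\otimes\nu,\qquad\mathsf A=\frac{\Pi}{W}.$$
We study the problem
$$\operatorname{div}Z=u-v\cdot X\ \text{ in }C^\circ,\qquad Z\text{ tangent to the walls}.\tag{3.1}$$

Let $Lf=\operatorname{div}(\mathsf A\nabla f)$. Differentiating (3.1) gives $L\nabla u=\nabla u-v$. So, for every smooth convex function $\Phi$,
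$$L\Phi(\nabla u)=D\Phi\cdot(\nabla u-v)+\operatorname{tr}(D^2\Phi\,D^2u\,\mathsf A\,D^2u)\ge\Phi(\nabla u)-\Phi(v).\tag{3.2}$$

**Lemma 3.1.** *Problem (3.1) has a weak solution $u=u_\varepsilon$, smooth on $C'$, with $|\nabla u|\le2$ and $|u-v\cdot X|\le\Lambda$. The constant $\Lambda$ is independent of $\varepsilon$.*

*Proof.* Exhaust $C^\circ$ by smooth bounded convex domains $\Omega$, with outer normal $\mathbf n$. We use the classical existence theorem for capillary graphs with positive gravity [Ge, SS]. It gives a solution $w\in C^\infty(\overline\Omega)$ of
$$\operatorname{div}\frac{\nabla w}{\sqrt{1+|\nabla w|^2}}=\varepsilon w-v\cdot X,\qquad\frac{\nabla w\cdot\mathbf n}{\sqrt{1+|\nabla w|^2}}=\psi\ \text{ on }\partial\Omega,$$
for any smooth $\psi$ with $\sup|\psi|<1$. Take $\psi=v\cdot\mathbf n$. Then $u=\varepsilon w$ solves the analogue of (3.1) on $\Omega$.

Let $F(P)=\sqrt{\varepsilon^2+|P|^2}-v\cdot P$ and $f=F(\nabla u)-F(v)$. By (3.2), $Lf\ge f$. Also $\mathsf A\nabla f=(Z\cdot\nabla)Z$. Since $Z$ is tangent to the convex boundary,
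$$\mathbf n\cdot\mathsf A\nabla f=-Z\cdot(Z\cdot\nabla)\mathbf n\le0\quad\text{on }\partial\Omega.$$
Multiplying $Lf\ge f$ by $f_+$ and integrating gives $f\le0$. Thus $(1-|v|)|\nabla u|\le F(v)\le2(1-|v|)$.

Fix a closed unit ball $B\subset C^\circ$. Since $|Z|\le2$, the average of $u-v\cdot X=\operatorname{div}Z$ over any unit ball in $\Omega$ is at most $2n$ in absolute value. So the solutions are locally uniformly bounded. By interior estimates, a subsequence converges smoothly in $C^\circ$ to a weak solution of (3.1). Averaging over the balls $X+B$, $X\in C$, gives the bound $\Lambda$.

The gradient bound makes the equation uniformly elliptic for fixed $\varepsilon$. Lipschitz solutions of such a smooth conormal problem are smooth up to smooth portions of the boundary [LU, Ch. 10]. $\square$

We record the boundary conditions for the derivatives of $u$. On a wall with inward unit normal $N$, write $\partial f=N\cdot\Pi\nabla f$. Differentiating $\nu\cdot N=v\cdot N$ in a tangential direction $e$ gives $\partial(e\cdot\nabla u)=0$. Hence, for some function $\vartheta$ on the wall,
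$$\partial(\nabla u)=\vartheta WN,\qquad\partial W=\vartheta(v\cdot N)W,\qquad\partial\nu=\vartheta\big(N-(v\cdot N)\nu\big).\tag{3.3}$$

**Lemma 3.2.** *$Z\in\mathcal K$ throughout $C'$.*

*Proof.* We must show that the functions
$$h_a=W\,Z\cdot n_a=\nabla u\cdot n_a-c_aW$$
are nonnegative. Each is a concave function of $\nabla u$, whose value at $v$ is $c_a(1-\sqrt{\varepsilon^2+|v|^2})\ge0$. So (3.2) gives $Lh_a\le h_a$.

The matrix $Q_{ab}=n_a\cdot n_b-c_ac_b$ is positive definite, because $|v|<1$. Its off-diagonal entries are nonpositive. On wall $a$ we have $h_a=0$ and, by (3.3),
$$\partial h_b=\pm\vartheta WQ_{ab},\tag{3.4}$$
with a sign independent of $b$.

For $h\in\mathbb R^n$ define
$$\delta(h)=\max_{\lambda\in[0,\infty)^n}\Big(-\lambda\cdot h-\tfrac12\lambda\cdot Q\lambda\Big).$$
This function is convex and $C^{1,1}$, with gradient $-\lambda$, where $\lambda=\lambda(h)$ is the maximizer. It is nonnegative, and vanishes exactly when all $h_a\ge0$. The optimality conditions are
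$$h+Q\lambda\ge0,\qquad\lambda_a(h+Q\lambda)_a=0.$$
In particular $2\delta=-\lambda\cdot h$.

If $h_a=0$, then $(Q\lambda)_a=0$. This is immediate when $\lambda_a>0$. When $\lambda_a=0$, optimality gives $(Q\lambda)_a\ge0$, while the signs of the entries of $Q$ give $(Q\lambda)_a\le0$.

Now regard $\delta=\delta(h(X))$ as a bounded function on $C'$. By (3.4) and the previous paragraph, $\partial\delta=0$ on every wall. By convexity,
$$L\delta\ge-\sum_a\lambda_aLh_a\ge-\lambda\cdot h=2\delta\quad\text{a.e.}$$
Multiply by $\chi^2\delta$, where $\chi$ is a test function, and integrate. Since $\mathsf A\le\varepsilon^{-1}I$, we obtain
$$2\varepsilon\int\chi^2\delta^2\le\int|\nabla\chi|^2\delta^2.$$
By density we may take $\chi=e^{-\sqrt\varepsilon|X|}$. This gives $\delta\equiv0$. $\square$

## 4. Stability and nondegeneracy

Use the notation
$$dV=W\,dX,\qquad\langle a,b\rangle=a\cdot\Pi b,\qquad\|a\|^2=\langle a,a\rangle\le|a|^2.$$
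Put $\varphi=1/W$ and $G=v\cdot\nu+\varepsilon^2\varphi$. By (2.1),
$$|v|^2\le G\le|v|+\varepsilon\le1.$$

**Lemma 4.1.** *There is a nonnegative Radon measure $\mu$ on $C'$ such that*
$$\int\langle\nabla\varphi,\nabla f\rangle\,dV=\int\varphi f\,d\mu+\int(1-G\varphi)f\,dV\tag{4.1}$$
*for all test functions $f$, and*
$$\int\sum_i\langle\nabla Z_i,\nabla\Psi_i\rangle\,dV=\int\nu\cdot\Psi\,d\mu+\int(v-G\nu)\cdot\Psi\,dV\tag{4.2}$$
*for all test vector fields $\Psi$ tangent to the walls.*

*Proof.* Let $\Delta f=W^{-1}\operatorname{div}(W\Pi\nabla f)$ and $\kappa=\operatorname{tr}((\mathsf AD^2u)^2)\ge0$. The identity in (3.2) gives $LW=\kappa+W-G$. Since $W\Pi\nabla\varphi=-\mathsf A\nabla W$, it follows that
$$-\Delta\varphi=(\kappa-G)\varphi+1.$$
For any $f$ we have $\Delta(\varphi f)=f\Delta\varphi+Lf$. Applying this to the components of $\nabla u$ gives
$$-\Delta\nu=(\kappa-G)\nu+v.$$

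On a wall put $\kappa_\partial=\vartheta\,v\cdot N$. By (3.3), $\partial\varphi=-\kappa_\partial\varphi$, and $\Psi\cdot\partial\nu=-\kappa_\partial\,\nu\cdot\Psi$ for tangent $\Psi$. Integration by parts gives (4.1) and (4.2) with
$$\mu=\kappa\,dV+\kappa_\partial W\,\mathcal H^{n-1}\llcorner\partial C.$$

It remains to check the sign of $\kappa_\partial$. On wall $a$, the function $(v\cdot N)(Z\cdot N)=c_aZ\cdot n_a$ vanishes, and by Lemma 3.2 it is nonnegative in $C'$. The vector $\Pi N$ points inward. Therefore
$$0\le\partial\big((v\cdot N)(Z\cdot N)\big)=\kappa_\partial(1-c_a^2).\qquad\square$$

We next bound $\mu$ using the nonnegative components of $Z$. For a triangle factor, use the three vectors
$$(\sqrt3/2,-1/2),\qquad(\sqrt3/2,1/2),\qquad(0,1).$$
For the cube factor, use $e_1,\dots,e_4$. Let $\mathcal R\subset\mathbb R^n$ consist of the vectors $(e,0)$ from the first factor and $(0,-e)$ from the second. Then $Z\cdot e\ge0$ and $v\cdot e\ge0$ for all $e\in\mathcal R$.

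We can write $v=\sum_{e\in\mathcal R}r_ee$ with $r_e\ge0$. Put $s_e=\sqrt{r_e\,v\cdot e}$. Explicitly:

- For a triangle, $r=(\tau/3,\tau/3,0)$ and $s=(\tau/\sqrt6,\tau/\sqrt6,0)$.
- For the cube, $r=s=(1/\sqrt2,0,0,0)$.

A wall reflection $R$ sends each $e\in\mathcal R$ either to $-e$ or to an element of $\mathcal R$. Call $f=(f_e)_{e\in\mathcal R}$ *admissible* if, on each wall, $f_e=0$ when $Re=-e$ and $f_e=f_{Re}$ otherwise.

**Lemma 4.2.** *Every admissible family $f$ of test functions satisfies*
$$\int\Big(|f|^2+\frac{(s\cdot f)^2}{\zeta}\Big)d\mu\le\int\big(\|\nabla f\|^2+G|f|^2\big)dV.\tag{4.3}$$

*Proof.* For $\eta>0$ put $z_e=Z\cdot e+\eta\varphi>0$. The field $\Psi=\sum_e(f_e^2/z_e)e$ is tangent to each wall. Indeed, $RZ=Z$ there, so admissibility gives $R\Psi=\Psi$.

Add (4.2) for this field to $\eta$ times (4.1) for the function $\sum_ef_e^2/z_e$. The result is
$$\sum_e\int\Big\langle\nabla z_e,\nabla\frac{f_e^2}{z_e}\Big\rangle dV=\sum_e\int f_e^2\Big(1+\frac{v\cdot e}{z_e}\Big)d\mu+\sum_e\int f_e^2\Big(\frac{(1-G)\,v\cdot e+\eta}{z_e}-G\Big)dV.$$
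By Picone's inequality $\langle\nabla z,\nabla(f^2/z)\rangle\le\|\nabla f\|^2$, the left side is at most $\int\|\nabla f\|^2dV$. The last sum is at least $-\int G|f|^2dV$. Finally, Cauchy–Schwarz and (2.1) give
$$\sum_e\frac{f_e^2\,v\cdot e}{z_e}\ge\frac{(s\cdot f)^2}{\sum_er_ez_e}\ge\frac{(s\cdot f)^2}{\zeta+\eta\varphi\sum_er_e}.$$
Let $\eta\to0$. $\square$

The strength of (4.3) comes from the smallness of $\zeta$. We combine it with the following Hardy inequality, proved in Section 5.

**Lemma 4.3.** *There is a bounded smooth admissible map $\xi:C'\to\mathbb R^{\mathcal R}$, independent of $\varepsilon$, such that $s\cdot\xi=\sqrt\zeta$ and*
$$\int|\nabla\xi|^2w^2\,dV\le\int\|\nabla w\|^2\,dV$$
*for every test function $w$.*

**Proposition 4.4.** *There are constants $k,\Lambda'>0$, independent of $\varepsilon$, such that*
$$\int_C\frac{e^{-2k|X|}}{v\cdot\nabla u_\varepsilon}\,dX\le\Lambda'.$$

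*Proof.* Given a test function $\psi$, put $w=\psi/\sqrt{1+|\xi|^2}$ and $f=w\xi$. Then
$$\psi^2=w^2+|f|^2=\frac{(s\cdot f)^2}{\zeta}+|f|^2.$$
Split the derivative of $(w,f)=w(1,\xi)$ into its components parallel and perpendicular to $(1,\xi)$. This gives
$$\|\nabla w\|^2+\|\nabla f\|^2\le\|\nabla\psi\|^2+w^2|\nabla\xi|^2.$$
Lemmas 4.2 and 4.3 now yield the stability inequality
$$\int(\|\nabla\psi\|^2+G\psi^2)\,dV-\int\psi^2d\mu\ \ge\ \int Gw^2\,dV\ \ge\ c_0\int\psi^2dV,\tag{4.4}$$
where $c_0=|v|^2/(1+\sup|\xi|^2)$.

Take $\psi=\chi\varphi$, with $\chi$ a test function. By (4.1) with $f=\chi^2\varphi$, the left side of (4.4) equals $\int(\varphi^2\|\nabla\chi\|^2+\chi^2\varphi)\,dV$. Hence
$$c_0\int\frac{\chi^2}{W}\,dX\le\int\frac{|\nabla\chi|^2}{W}\,dX+\int\chi^2\,dX.$$
Since $1/W\le1/\varepsilon$, this extends by density to $\chi=e^{-k|X|}$. Choose $k^2=c_0/2$ and absorb the gradient term. To conclude, use $v\cdot\nabla u_\varepsilon=W\,v\cdot\nu\ge|v|^2W$. $\square$

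## 5. Proof of Lemma 4.3

### 5.1 A Hardy inequality

Let $\alpha,\beta$ be as in (2.1), so that $\alpha=u_\rho/W$ and $\beta=-u_\sigma/W$. For a smooth function $F$ on $C'$, set
$$T=F(\beta\hat x+\alpha\hat y).$$
This field is tangent to the walls and orthogonal to $\nu$, so $\Pi T=T$.

In the divergence of $WT=F(-u_\sigma\hat x+u_\rho\hat y)$, the second derivatives of $u$ cancel. Expanding $\int\|\nabla w+wT\|^2dV\ge0$ and integrating by parts therefore gives
$$\int\|\nabla w\|^2dV\ge\int\Theta w^2dV,$$
where
$$\Theta=\beta\Big(F_\rho+\frac F\rho\Big)+\alpha\Big(F_\sigma+\frac{(d-1)F}\sigma\Big)-F^2(\alpha^2+\beta^2).\tag{5.1}$$
It suffices to choose $\xi$ and $F$ with $|\nabla\xi|^2\le\Theta$.

### 5.2 The map $\xi$

On a triangle factor define
$$g=\frac{\sqrt6}\tau\Big(\frac{1-\omega}2,\frac{1+\omega}2,\omega\Big),\qquad\omega=\sqrt2\sin\frac{3\theta}4.$$
Note that $\omega(0)=0$ and $\omega(\pi/3)=1$. In Case II let $\tilde g$ be the same map on the second factor. In Case I let
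$$\tilde g=\sqrt2\,(1,\omega_2,\omega_3,\omega_4),\qquad\omega_i=\frac4\pi\arctan\frac{y_i}{y_1}.$$
Each of these maps is admissible for its factor, and has inner product $1$ with the corresponding part of $s$. Thus
$$\xi=\sqrt\zeta\,\Big(\frac{\rho\,g}{\rho+\sigma},\frac{\sigma\,\tilde g}{\rho+\sigma}\Big)$$
is bounded, smooth and admissible on $C'$, and $s\cdot\xi=\sqrt\zeta$.

Put $t=\rho/\sigma$ and $b=t/(1+t)^2\le1/4$. Radial and angular derivatives are orthogonal, so
$$\frac{\rho\sigma|\nabla\xi|^2}\zeta=b\big(\rho^2|\nabla g|^2+\sigma^2|\nabla\tilde g|^2\big)+b(1-2b)\big(|g|^2+|\tilde g|^2\big).\tag{5.2}$$
For a triangle,
$$\tau^2\rho^2|\nabla g|^2=\frac{81}8\cos^2\frac{3\theta}4,\qquad\tau^2|g|^2=3+18\sin^2\frac{3\theta}4.$$
We have $b(1-2b)\le\frac18$ and $\frac{81}8b\le\frac94+\frac98b$. So a triangle factor contributes to (5.2) at most
$$\frac{21+9b}{8\tau^2}\le\frac{93}{32\tau^2}.\tag{5.3}$$

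### 5.3 Case II

Here $\tau^2\ge1.44$ and $\zeta\le\sqrt{0.96}-0.96<0.0198$. By (5.3), $\rho\sigma|\nabla\xi|^2<0.08$.

Take $F=0.3\,(\rho\sigma)^{-1/2}$, and put $S=\alpha^2+\beta^2$. By (2.1), $\alpha^2,\beta^2\ge0.12$. Hence $S\in[0.24,1]$ and $\alpha^2\beta^2\ge0.12(S-0.12)$. By (5.1) and the arithmetic–geometric mean inequality,
$$\rho\sigma\Theta\ge0.3\sqrt{\alpha\beta}-0.09S\ge0.3\big(0.12(S-0.12)\big)^{1/4}-0.09S.$$
The last expression is concave in $S$, and exceeds $0.081$ at both endpoints. This proves Case II.

### 5.4 Case I

Here $\zeta=\sqrt{5/6}-5/6<0.08$. Put $m=\sigma^2/y_1^2\in[1,4]$.

**Upper bound for $|\nabla\xi|^2$.** Let $a_i=y_i^2/y_1^2\in[0,1]$ for $i=2,3,4$, so that $\sum a_i=m-1$. Concavity of the sine on $[0,\pi/4]$ gives
$$\omega_i^2\le\frac{2a_i}{1+a_i}\le\frac{1+a_i}2.$$
Thus $|\tilde g|^2\le4+m$. Since $1/(1+a_i)\le1-a_i/2$, we also have
$$\sigma^2|\nabla\tilde g|^2=\frac{32}{\pi^2}\,m\sum_i\frac1{1+a_i}\le\frac{16}{\pi^2}\,m(7-m).$$
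Inserting these bounds and the left side of (5.3) into (5.2) gives
$$\rho\sigma|\nabla\xi|^2\le\frac14+\frac m{100}+\big(0.09+0.13\,m(7-m)\big)b.\tag{5.4}$$

**Lower bound for $\Theta$.** Take $F=1/(\sqrt2y_1)=c/\sigma$, where $c=\sqrt{m/2}$ is independent of $\rho$ and $\sigma$. With $B=c\beta$, formula (5.1) becomes
$$\rho\sigma\Theta=B+t\,(2c\alpha-c^2\alpha^2-B^2).$$
We have $\alpha\in[1/\sqrt{12},1]$ and $1+1/\sqrt{12}<\sqrt2\le2/c$. So $2c\alpha-c^2\alpha^2$ is smallest at $\alpha=1/\sqrt{12}$, where it equals
$$D(m):=\sqrt{m/6}-m/24.$$

We claim that
$$\tfrac12\le B\le\sqrt{D(m)}.\tag{5.5}$$
Write the second component of $Z$ as $-z/\sqrt2$, with $z=(z_1,z')\in C_2$. Then $2B=1+z\cdot y/y_1\ge1$.

The first component of $\nu$ has squared length at least $1/3$, so $(1+z_1)^2+|z'|^2\le4/3$. Since $|z|\le2z_1$, this implies $|z|+|z|^2\le1/3$. Hence $|z|<0.264$ and $|z'|^2\le\frac34|z|^2<0.053$. Cauchy–Schwarz now gives two bounds:
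$$4B^2\le\big((1+z_1)^2+3|z'|^2\big)\Big(1+\frac{m-1}3\Big)\le0.48(m+2),$$
$$4B^2\le(1+0.264\sqrt m)^2.$$

- On $1\le m\le2$, the first bound is below $4D(m)$. By concavity of $D$ it suffices to check the endpoints, where $1.44<1.46$ and $1.92<1.97$.
- On $2\le m\le4$, the second bound minus $4D(m)$ is convex in $\sqrt m$. It is negative at the endpoints, where $1.89<1.97$ and $2.34<2.59$.

This proves (5.5). By concavity in $B$,
$$\rho\sigma\Theta\ge\min\Big\{\frac12+\Big(D(m)-\frac14\Big)t,\ \sqrt{D(m)}\Big\}.\tag{5.6}$$

**Comparison.** For fixed $t$, the right side of (5.6) is concave in $m$. On a unit interval, $m(7-m)$ exceeds its chord by at most $1/4$. So it suffices to show, for $m=1,2,3,4$, that the right side of (5.6) is at least
$$R_m=\frac14+\frac m{100}+K_mb,\qquad K_m=0.09+0.13\Big(m(7-m)+\frac14\Big).$$

We use $b\le1/4$ and the tangent-line bound
$$b\le\frac{2t_0^2+(1-t_0)t}{(1+t_0)^3}\qquad(0\le t_0\le1,\ t\ge0).$$
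After clearing denominators, this bound reads $(t-t_0)^2\big(2+(1-t_0)t\big)\ge0$. We obtain:

| $m$ | $K_m$ | $t_0$ | tangent bound for $R_m$ | $D-\frac14$ exceeds | constant bound for $R_m$ | $\sqrt D$ exceeds |
|---|---|---|---|---|---|---|
| 1 | 0.9025 | 1 | $0.486$ | 0.116 | 0.49 | 0.60 |
| 2 | 1.4225 | 1/2 | $0.481+0.211t$ | 0.244 | 0.63 | 0.70 |
| 3 | 1.6825 | 3/7 | $0.492+0.330t$ | 0.332 | 0.71 | 0.76 |
| 4 | 1.6825 | 2/5 | $0.487+0.368t$ | 0.399 | 0.72 | 0.80 |

In every row, $R_m$ is below both terms in (5.6). This proves Lemma 4.3. $\square$

## 6. Construction of the cones

### 6.1 Calibrated sets

Let $\mathcal N$ be the closed convex cone generated by $v+\mathcal K$. Let $E\subset C$ have locally finite perimeter in $C^\circ$, with inner unit normal $\nu_E$.

We say that $E$ is *calibrated by $(Z,H)$* if $Z:C\to\mathcal K$ is measurable, $H\in L^\infty(C)$, $\nu_E\in\mathcal N$ almost everywhere on $C^\circ\cap\partial^*E$, and for all nonnegative $\chi\in C_c^1(\mathbb R^n)$,
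$$\int_C(Z\cdot\nabla\chi+H\chi)=0,\tag{6.1}$$
$$\int_{C^\circ\cap\partial^*E}\chi\,(1-v\cdot\nu_E)\,d\mathcal H^{n-1}\le-\int_E(Z\cdot\nabla\chi+H\chi).\tag{6.2}$$

Since $|v|<1$, (6.2) bounds the perimeter of $E$ on bounded subsets of $C^\circ$. The left side of (6.2) is lower semicontinuous under $L^1_{\rm loc}$ convergence. The condition $\nu_E\in\mathcal N$ says that $e\cdot D1_E\ge0$ in $C^\circ$ for every $e$ in the dual cone $\mathcal N^*$, so it also passes to limits.

Consequently, any sequence of calibrated sets with $H$ uniformly bounded has a subsequence converging in $L^1_{\rm loc}$ to a calibrated set, with $Z$ and $H$ converging weakly-$*$.

Extend $E$ and $H$ to $\mathbb R^n$ by $\Gamma$-invariance, and $Z$ by equivariance. Define the partition $\mathcal E$ by
$$A_i=E\cap(S_i\times\mathbb R^d),\qquad B_j=E^c\cap(\mathbb R^2\times S_j').$$
Give it tension $1$ between an $A_i$ and a $B_j$, and tension $\tau$ otherwise.

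**Proposition 6.1.** *Let $E$ be calibrated by $(Z,H)$. If a partition $\mathcal F$ agrees with $\mathcal E$ outside a compact subset of a ball $B$, then*
$$\|\mathcal E\|(B)\le\|\mathcal F\|(B)+\|H\|_\infty\sum_k|E_k\triangle F_k|.$$
*No symmetry is required of $\mathcal F$.*

*Proof.* By (6.1), $\operatorname{div}Z=H$ in $\mathbb R^n$. Assign to the labels the fields
$$\Xi_{A_i}=(p_i,0)+Z,\qquad\Xi_{B_j}=(0,Y_j(y)).$$

We check that $|\Xi_k-\Xi_l|\le\gamma_{kl}$. For two $A$ labels this is clear, and for two $B$ labels it is Lemma 2.1(2). For a mixed pair we may work in $C$, where $Z=(Z_x,Z_y)\in C_1\times(-C_2)$. Then $p_i\cdot Z_x\le p_1\cdot Z_x$, and Lemma 2.1(3) gives
$$|\Xi_{A_i}-\Xi_{B_j}|^2\le|p_1+Z_x|^2+|q_1-Z_y|^2=|v+Z|^2\le1.$$

Choose a nonnegative $\chi\in C_c^1(\mathbb R^n)$ equal to $1$ on $B$, and put
$$I(\mathcal F)=-\sum_k\int_{F_k}\operatorname{div}(\chi\Xi_k).$$
Mollifying the fields preserves the pairwise bounds. The divergence theorem for the mollified fields therefore gives, in the limit,
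$$I(\mathcal F)\le\int\chi\,d\|\mathcal F\|.$$
Moreover, $|I(\mathcal E)-I(\mathcal F)|\le\|H\|_\infty\sum_k|E_k\triangle F_k|$.

It remains to prove $I(\mathcal E)\ge\int\chi\,d\|\mathcal E\|$. Since $Y_j=q_j$ on $B_j$,
$$I(\mathcal E)=I_0-\int_E(Z\cdot\nabla\chi+H\chi),$$
where $I_0$ is formed with the constant fields $(p_i,0)$ and $(0,q_j)$.

By the divergence theorem, $I_0$ is an integral of $\chi$ times a density over the interfaces. The density is $\tau$ on interfaces between two $A$ regions or two $B$ regions, since these lie on walls between adjacent sectors. On $\partial^*E\cap C^\circ$ it is $v\cdot\nu_E$, and symmetrically in the other chambers. The mirrors carry no perimeter of $E$, because its two traces there agree.

Adding (6.2), summed over the chambers, raises the density on $\partial^*E$ to $1$. $\square$

### 6.2 A calibrated set whose boundary contains the origin

Put $C^+=C\cap\{\rho>4\sigma\}$ and $C^-=C\cap\{\sigma>4\rho\}$. By (2.1), every nonzero $P\in\mathcal N$ satisfies $P\cdot X>0$ on $C^+$ and $P\cdot X<0$ on $C^-$.

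**Proposition 6.2.** *There is a calibrated set $E$ with $C^+\subset E$ and $E\cap C^-=\emptyset$, up to null sets.*

*Proof.* Let $\varepsilon\to0$. Along a subsequence, $u_\varepsilon\to u$ locally uniformly and $Z_\varepsilon\rightharpoonup Z$ weakly-$*$. By convexity, $Z\in\mathcal K$ and $\nabla u\in\mathcal N$ almost everywhere. Equation (6.1) holds with the bounded function $H=u-v\cdot X$.

Test (3.1) with $\chi u_\varepsilon$, and (6.1) with $\chi u$. Comparing the results gives
$$\int\chi\,Z_\varepsilon\cdot\nabla u_\varepsilon\to\int\chi\,Z\cdot\nabla u.$$
Also $Z_\varepsilon\cdot\nabla u_\varepsilon\ge|\nabla u_\varepsilon|-v\cdot\nabla u_\varepsilon-\varepsilon$. Lower semicontinuity yields
$$Z\cdot\nabla u\ge|\nabla u|-v\cdot\nabla u\quad\text{a.e.}$$

Let $E=\{u>u(0)\}$. Approximate $1_E$ pointwise and boundedly by functions $f$ which are smooth nondecreasing functions of $u$. Then $\nabla f\in\mathcal N$, and
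$$\int\chi(|\nabla f|-v\cdot\nabla f)\le\int\chi\,Z\cdot\nabla f=-\int f\,(Z\cdot\nabla\chi+H\chi).$$
Passing to the limit shows that $E$ is calibrated.

By Proposition 4.4 and the convexity of $s\mapsto1/s$,
$$\int_C\frac{e^{-2k|X|}}{v\cdot\nabla u}\,dX\le\Lambda'.$$
In particular $\nabla u\ne0$ almost everywhere. Therefore $X\cdot\nabla u>0$ almost everywhere in $C^+$, and $X\cdot\nabla u<0$ almost everywhere in $C^-$. Integrating along rays from the origin finishes the proof. $\square$

### 6.3 Blow-up

Take $E$ from Proposition 6.2. Apply Proposition 6.1 to deformations of $\mathcal E$ by compactly supported flows. It shows that the rectifiable varifold with weight $\|\mathcal E\|$ has bounded generalized mean curvature. The monotonicity formula [Sn, §17] then gives $\|\mathcal E\|(B_r)=O(r^{n-1})$ as $r\to0$, and
$$\int_{B_1\cap\partial^*E}\frac{(X\cdot\nu_E)^2}{|X|^{n+1}}\,d\mathcal H^{n-1}<\infty.$$
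Here $B_r$ denotes the ball of radius $r$ about the origin.

The set $E/r$ is calibrated by $(Z(rX),rH(rX))$. Along a sequence $r\to0$, these sets converge to a set $E_\infty$ calibrated with $H=0$. For fixed $R$, Cauchy–Schwarz gives
$$\int_{B_R\cap\partial^*(E/r)}|X\cdot\nu_{E/r}|\le\mathrm{const}\cdot R^n\Big(\int_{B_{rR}\cap\partial^*E}\frac{(X\cdot\nu_E)^2}{|X|^{n+1}}\Big)^{1/2}\longrightarrow0.$$
Thus $X\cdot D1_{E_\infty}=0$, so $E_\infty$ is a cone. It contains $C^+$ and misses $C^-$. By Proposition 6.1, its partition is minimizing.

### 6.4 The cone is not polyhedral

By (2.1), $K\setminus\{0\}$ lies in the interior of $\mathcal N^*$. In the convex set $C^\circ$, the function $1_{E_\infty}$ is nondecreasing in every direction of $\mathcal N^*$. Hence $E_\infty$ agrees almost everywhere in $C$ with an open conical Lipschitz epigraph $\tilde E$. Explicitly, $\tilde E$ is the sum of $\operatorname{int}\mathcal N^*$ and the set of density points of $E_\infty$ in $C^\circ$.

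Let $M=\partial\tilde E\cap C^\circ$. Only two regions occur in $C^\circ$, so $M$ is a stationary Lipschitz graph. It is therefore a real-analytic minimal hypersurface.

Fix $x$ in the interior of $C_1$ and a unit vector $\omega$ in the interior of $C_2$. The ray $\sigma\mapsto(x,\sigma\omega)$ passes from $C^+$ to $C^-$. By monotonicity it meets $M$ exactly once, at a point depending continuously on $(x,\omega)$. So $M$ is nonempty and connected.

Suppose $M$ has a flat open subset. By analyticity, $M=\{\nu\cdot X=0\}\cap C^\circ$ for a constant unit vector $\nu\in\mathcal N$. Every wall of $C$ contains points of both $C^+$ and $C^-$. So this hyperplane crosses the relative interior of every wall.

Along its intersection with wall $a$, the sheet $M$ meets its mirror image. The sum of their unit conormals has length $2|\nu\cdot n_a|=2\nu\cdot n_a$. There are two possibilities.

- If the wall separates two sectors, exactly one further sheet is present, with tension $\tau$. Balance of forces gives $2\nu\cdot n_a=\tau$.
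- Otherwise there is no further sheet, and $\nu\cdot n_a=0$.

In both cases $\nu\cdot n_a=c_a=v\cdot n_a$. The $n_a$ form a basis, so $\nu=v$. This is impossible, because $|v|<1$.

Thus $M$ has no flat open subset. This proves Theorem B, and all of Theorem A except its last sentence.

### 6.5 Almgren minimality

Consider Case I. Use the open representatives of the regions obtained from the two open sides of $\partial\tilde E$, and let $\Sigma$ be the complement of their union.

Every wall contains a direction in $\operatorname{int}\mathcal N^*$. By Fubini's theorem, $\partial\tilde E$ therefore meets the walls in an $\mathcal H^5$-null set. It follows that $\|\mathcal E\|=\mathcal H^5\llcorner\Sigma$. The product of the partition with $\mathbb R^{n-6}$ is also minimizing, by slicing. We keep the notation $E_k$ and $\Sigma$ for the product.

Let $f$ be Lipschitz, with $f(B)\subset B$ and $f=\mathrm{id}$ outside a closed ball $B$. For $X\notin f(\Sigma)$, the degrees $\deg(f,E_k,X)$ are locally constant and sum to $1$. Outside $B$ they equal $1_{E_k}(X)$.

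Let $F_k$ be the set of points $X\notin f(\Sigma)$ for which $k$ is the least index with nonzero degree. Then $\partial F_k\subset f(\Sigma)$, so $\mathcal F=(F_k)$ is a partition, and it agrees with $\mathcal E$ outside $B$. For any larger open ball $B'$,
$$\mathcal H^{n-1}(\Sigma\cap B')=\|\mathcal E\|(B')\le\|\mathcal F\|(B')\le\mathcal H^{n-1}(f(\Sigma)\cap B').$$
Subtracting the common part outside $B$ completes the proof of Theorem A. $\square$
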